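\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}{Assumption}
\renewcommand{\theassumption}{\Alph{assumption}}

\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cT}{\mathcal T}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\step}[2]{\medskip\noindent\emph{Step #1. #2}\ }
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\begin{document}

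\begin{center}
\textbf{\LARGE Norms of random projections and optimal lower bounds\\[2mm] for the vector in subspace problem}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Suppose that one party holds a unit vector in $\R^n$ and another holds a subspace of dimension $n/2$. A single message of $\log_2 n$ qubits decides whether the vector lies in the subspace or in its orthogonal complement. The classical randomized communication complexity of this problem is $O(\sqrt n)$ by a result of Raz, and $\Omega(n^{1/3})$ by a result of Klartag and Regev. In this article we close the gap by showing that the complexity is of order $\sqrt n$, with no restriction on the interaction. More generally, when the vector is first passed through $r-1$ orthogonal matrices held alternately by the two parties, the complexity is of order $n^{1-1/(2r)}$. For $r=2$ this gives the order $n^{3/4}$ for the problem in Raz's exponential separation of quantum and classical communication. We also find the cost of estimating the squared norm of the projection to any accuracy $\varepsilon\in[n^{-1/2},1/4]$. The proof uses rotation invariance to reduce a protocol to a function of the norm of a random projection, and then interpolates in the dimension of that projection. Along the way, we obtain a dimension-free bound on the correlation between a protocol and an inner product.
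\end{abstract}

\noindent{\bf Subject Classification (MSC 2020)}: 68Q11; 60D05; 52A23; 81P45

\section{Introduction}

\subsection{Motivation and context}

A state of $q$ qubits is described by a vector in dimension $n=2^q$. A basic question in quantum information is how many classical bits are needed to replace it in a communication task. For tasks with a yes-or-no answer, this is a question about projections. In the \emph{vector in subspace problem}, which goes back to Kremer \cite{Kre95}, Alice holds $u\in S^{n-1}$ and Bob holds a subspace $H\subset\R^n$ of dimension $n/2$. They are promised that $u\in H$ or $u\in H^\perp$, and must decide which. If Alice sends $u$ as a quantum state, then Bob finds the answer with one measurement.

Raz \cite{Raz99} observed that $O(\sqrt n)$ classical bits suffice. Klartag and Regev \cite{KR11} proved that every randomized protocol needs $\Omega(n^{1/3})$ bits, and thereby showed that one quantum message can be exponentially stronger than classical interaction. They left open the problem of closing the gap between the exponents $1/3$ and $1/2$.

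We approach this problem through an idea from the work of Kim, Liao and Ramanan \cite{KLR22} on large deviations of random projections. They use rotation invariance to remove all information about a vector except its length. The norm of its projection onto a random $k$-dimensional subspace is then that length multiplied by
\begin{equation}\label{eq-ratio}
 |\zeta^{(k)}|\,/\,|\zeta^{(n)}|,
\end{equation}
where $\zeta^{(k)}=(\zeta_1,\dots,\zeta_k)$ and the $\zeta_i$ are independent standard Gaussian variables; see \cite[Lemmas 4.1 and 4.2, and (5.1)]{KLR22}. With this classical representation they treat constant, sublinear and linear $k$ in one framework.

The promise in the vector in subspace problem places the ratio \eqref{eq-ratio} at one of its two extreme values, far outside the thin shell in which it concentrates. However, a value that is a large deviation for one projection dimension is typical for another. We therefore move the dimension through all three regimes in steps of two. Each step turns out to be exactly a covariance computed for \emph{independent} inputs, and such covariances can be bounded sharply. We use this reduction from \cite{KLR22}, but not the large deviation principles proved there.

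\subsection{Contributions and outline of the paper}

Our results, which are stated precisely in Section \ref{sec-main}, are the following.
\begin{enumerate}
\item \emph{The decision problem (Theorem \ref{th-decision}):} The vector in subspace problem has randomized complexity of order $\sqrt n$. Its extension with $r-1$ intermediate orthogonal matrices has complexity of order $n^{1-1/(2r)}$, for every fixed $r$.
\item \emph{Simulation of quantum messages (Corollary \ref{cor-quantum}):} The largest randomized complexity of a partial function computable with one message of $q$ qubits is of order $2^{q/2}$. An analogous statement holds for a register that is sent $r$ times.
\item \emph{The estimation problem (Theorem \ref{th-estimation}):} Estimating the squared norm of the projection to accuracy $\varepsilon\in[n^{-1/2},1/4]$ costs on the order of $n^{1-1/(2r)}\varepsilon^{-1/r}$ bits.
\item \emph{A general correlation bound (Theorem \ref{th-corr}):} Under a moment condition on two independent random vectors, an $\ell$-bit protocol moves the conditional mean of their inner product by $O(\sqrt\ell)$ in $L^2$.
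\end{enumerate}
The moment condition is verified for our inputs in Section \ref{sec-ex}, and the correlation bound is proved in Section \ref{sec-corr}. Section \ref{sec-lower} contains the interpolation and the lower bounds. Section \ref{sec-upper} contains the matching protocols. A continuity estimate is deferred to Appendix \ref{app-cont}.

\subsection{Summary of prior work}

The order $\sqrt n$ was known under restrictions on the protocol. For one-way protocols, see Gavinsky, Kempe, Kerenidis, Raz and de Wolf \cite{GKKRW08}, and Gosset and Smolin \cite{GS19}, who also give one-way protocols for estimation. Grupel \cite{Gru17} obtained $\Omega(\sqrt n)$ for interactive protocols of bounded total rank. He also showed that a conjectured concentration inequality would imply the general case; we neither use nor prove that conjecture. For unrestricted protocols, the best lower bound of which we are aware is that of \cite{KR11}.

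The case $r=2$ is the problem for which Raz \cite{Raz99} proved a lower bound of order $\sqrt n$. The exponent $1-1/(2r)$ also appears in the comparison of $r$ quantum queries with classical queries \cite{AA15,BS21,SSW21}. Through lifting theorems, \cite{BS21,SSW21} give communication separations that are nearly optimal in terms of the input length. Lifting multiplies the number of qubits by a constant, so those results do not identify the exponent in terms of the dimension $n$, which is our parameter.

Several ingredients of our proof have precedents. Girish, Sinha, Tal and Wu \cite{GSTW23} studied the martingales of conditional means along a protocol, and inserted ``clean-up'' messages to control conditional covariances. They bounded the Fourier growth at levels one and two of protocols for XOR functions, and obtained a lower bound of $n^{1/3}$, up to logarithms, for the XOR lift of Forrelation. Theorem \ref{th-corr} is an abstract form of their method, without logarithmic losses. The orthogonal decomposition in its proof is an $L^2$ analogue of an information identity used by Hadar, Liu, Polyanskiy and Shayevitz \cite{HLPS19}, who also shift correlations by means of shared randomness. Chains of subspaces and spherical harmonics appear in \cite{KR11}, where they are applied to one rectangle at a time. The upper bounds iterate Raz's protocol, and we claim no novelty for them.

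\subsection{Basic definitions and background results}\label{sec-back}

We write $|\cdot|$ for the Euclidean norm, which for matrices and tensors is the Hilbert--Schmidt norm. The operator norm is $\|\cdot\|_{\rm op}$, the $L^p$ norm is $\|\cdot\|_p$, and $a\vee b$ and $a\wedge b$ denote the maximum and minimum. The Grassmannian of $j$-dimensional subspaces of $\R^m$ is $\mathbb G_{m,j}$, and $P_H$ is the orthogonal projection onto $H$. Constants $c,C\in(0,\infty)$ may change from line to line and depend only on $r$ (in Section \ref{sec-corr}, only on $\gamma$). We write $A\asymp B$ if $cB\le A\le CB$.

\begin{definition}
A \emph{deterministic protocol of cost $\ell$} is a binary tree of depth at most $\ell$. At each internal node a specified player sends a bit, which is a Borel function of that player's input. Each leaf carries an output. The leaf that is reached is the \emph{transcript} $\cT$. A \emph{randomized protocol of cost $\ell$} is such a protocol chosen, in a jointly measurable way, by public coins independent of the inputs. A protocol \emph{accepts} if it outputs $1$. The \emph{complexity} of a task is the least cost of a randomized protocol that succeeds with probability at least $2/3$ on every admissible input.
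\end{definition}

The inputs that reach a given node form a product set. Hence independent inputs remain independent after conditioning on any initial part of the transcript. We use the following standard facts.
\begin{enumerate}
\item[(B1)] (Burkholder's inequality \cite{Bur88}.) If $(M_t)$ is a martingale in a Euclidean space with $M_0=0$, and $p\ge2$, then $\|(\sum_{s\le t}|M_s-M_{s-1}|^2)^{1/2}\|_p\le(p-1)\|\,|M_t|\,\|_p$.
\item[(B2)] (Bernstein's inequality; see \cite{Ver18}.) If $g$ is a standard Gaussian vector, $Q$ is a square matrix and $p\ge2$, then $\|\ip{g}{Qg}-\Tr Q\|_p\le C(\sqrt p\,|Q|+p\|Q\|_{\rm op})$.
\item[(B3)] (Poincar\'e inequality; see \cite{Led01}.) Let $m\ge2$. A function of independent uniform points of $S^{m-1}$ that is $1$-Lipschitz for the Euclidean product metric has variance at most $1/(m-1)$.
\end{enumerate}

For integers $i,j\ge1$ and $m=i+j$, let $\beta_{j,i}$ be the law of $|\zeta^{(j)}|^2/|\zeta^{(m)}|^2$. By \eqref{eq-ratio}, this is the law of $|P_Hu|^2$ for a unit vector $u$ and a uniform $H\in\mathbb G_{m,j}$. Its density $b_{j,i}(s)$ is proportional to $s^{j/2-1}(1-s)^{i/2-1}$ on $(0,1)$. Its mean is $j/m$ and its variance is at most $1/(2m)$. For a bounded Borel function $\varphi$ on $[0,1]$ and $\eta\in(0,1]$, set
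\begin{equation}\label{eq-PhiD}
 \Phi_{j,i}(\eta):=\int\varphi(\eta s)\,\beta_{j,i}(ds),\qquad
 D_{j,i}(\eta):=\int\varphi(\eta s)\Big(s-\frac jm\Big)\beta_{j,i}(ds).
\end{equation}

\begin{lemma}\label{lem-beta}
For $\eta_0\in(0,1]$,
\begin{align}
 \Phi_{j+2,i}(1)-\Phi_{j,i}(1)&=\frac mj\,D_{j,i}(1),\label{eq-dim}\\
 \Phi_{j,i+2}(1)-\Phi_{j,i+2}(\eta_0)&=\frac{m^2}{2i}\int_{\eta_0}^1D_{j,i}(\eta)\,\frac{d\eta}{\eta}.\label{eq-scale}
\end{align}
\end{lemma}

\begin{proof}
The first identity follows from $b_{j+2,i}(s)=(m/j)\,s\,b_{j,i}(s)$. Similarly $b_{j,i+2}(s)=(m/i)(1-s)b_{j,i}(s)$, and hence
\[
 \big(s\,b_{j,i+2}(s)\big)'=-\frac{m^2}{2i}\Big(s-\frac jm\Big)b_{j,i}(s).
\]
The function $s\,b_{j,i+2}(s)$ vanishes at $0$ and $1$. For smooth $\varphi$, integration by parts therefore gives $\eta\,\Phi_{j,i+2}'(\eta)=\frac{m^2}{2i}D_{j,i}(\eta)$, which yields \eqref{eq-scale}. Both sides of \eqref{eq-scale} are integrals of $\varphi$ against finite signed measures, so the identity extends to bounded Borel $\varphi$.
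\end{proof}

\section{Main results}\label{sec-main}

\subsection{Inputs and acceptance profiles}

Fix an integer $r\ge1$. For $1\le j<m$, let
\[
 \cI_r(m,j):=S^{m-1}\times O(m)^{r-1}\times\mathbb G_{m,j}.
\]
An input $x=(u,U_1,\dots,U_{r-1},H)$ consists of $r+1$ items, numbered from $0$ to $r$. Alice holds the even items and Bob holds the odd ones. The quantity of interest is
\[
 \rho(x):=|P_HU_{r-1}\cdots U_1u|^2\in[0,1].
\]
For $r=1$ there are no matrices. The group $O(m)^r$ acts on inputs by
\begin{equation}\label{eq-action}
 (O_0,\dots,O_{r-1})\cdot x:=\big(O_0u,\;O_1U_1O_0^T,\;\dots,\;O_{r-1}U_{r-1}O_{r-2}^T,\;O_{r-1}H\big).
\end{equation}
This action preserves $\rho$ and is transitive on each level set of $\rho$. Indeed, one can first turn every $U_a$ into the identity, and a pair $(u,H)$ is determined by $|P_Hu|$ up to a common orthogonal transformation.

From now on $n\ge4$ is even. For $s\in[0,1]$, let $\mu_s$ be the law obtained by applying a Haar distributed element of $O(n)^r$ to any $x\in\cI_r(n,n/2)$ with $\rho(x)=s$.

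\begin{definition}
The \emph{profile} of a randomized protocol on $\cI_r(n,n/2)$ is the function $\varphi:[0,1]\to[0,1]$ for which $\varphi(s)$ is the probability of acceptance when the input has law $\mu_s$.
\end{definition}

The profile is a Borel function by Fubini's theorem.

\subsection{Results for the decision problem}

Let $R_r(n)$ be the complexity of computing $\rho(x)$ for $x\in\cI_r(n,n/2)$, under the promise that $\rho(x)\in\{0,1\}$.

\begin{theorem}[decision]\label{th-decision}
The profile of every randomized protocol of cost $\ell\ge1$ on $\cI_r(n,n/2)$ satisfies
\begin{equation}\label{eq-adv}
 |\varphi(1)-\varphi(0)|\le C\sqrt n\,\Big(\frac\ell n\Big)^r.
\end{equation}
Moreover, $R_r(n)\asymp n^{1-1/(2r)}$. In particular, the vector in subspace problem has complexity $R_1(n)\asymp\sqrt n$.
\end{theorem}

The lower bound is proved in Section \ref{sec-pfdec}, and the upper bound in Section \ref{sec-upper}.

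To state a consequence, consider quantum protocols of the following form. Alice prepares a possibly mixed state of $q$ qubits, and the register is sent $r$ times between the players. Each of the first $r-1$ recipients applies a unitary to it, and the last one performs a two-outcome measurement. Every operation may depend on the input of the player who performs it. For $r=1$ this is the usual one-way model without prior entanglement.

\begin{corollary}[quantum messages]\label{cor-quantum}
Let $q\ge2$. Among partial Boolean functions on finite input sets that such a protocol computes with error at most $1/3$, the largest classical randomized complexity is $\asymp 2^{q(1-1/(2r))}$.
\end{corollary}

\subsection{Results for the estimation problem}

Let $R_r(n,\varepsilon)$ be the complexity of producing a number within $\varepsilon$ of $\rho(x)$, for arbitrary $x\in\cI_r(n,n/2)$.

\begin{theorem}[estimation]\label{th-estimation}
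If $n^{-1/2}\le\varepsilon\le1/4$, then $R_r(n,\varepsilon)\asymp n^{1-1/(2r)}\varepsilon^{-1/r}$.
\end{theorem}

The proof is given in Sections \ref{sec-pfest} and \ref{sec-upper}.

\subsection{A correlation bound for general inputs}

Both lower bounds rest on an estimate that involves no geometry. Its hypothesis has two parameters, an integer $\ell\ge1$ and a number $\gamma\ge1$.

\begin{assumption}\label{ass}
The random vector $\xi$ is bounded and centered, takes values in a finite-dimensional Euclidean space, and satisfies
\[
 \|\ip v\xi\|_p\le\sqrt p\,(1+p/\ell)^\gamma\,|v|\qquad\text{for all $v$ and all $p\ge2$.}
\]
\end{assumption}

\begin{theorem}[correlation]\label{th-corr}
Let Alice and Bob hold independent random inputs $X$ and $Y$. Suppose that $\xi=\xi(X)$ and $\chi=\chi(Y)$ take values in the same space and satisfy Assumption \ref{ass} with parameters $(\ell,\gamma)$. Then the transcript $\cT$ of any deterministic protocol of cost $\ell$ satisfies
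\[
 \big\|\E[\ip\xi\chi\mid\cT]\big\|_2\le C_\gamma\sqrt\ell,
\]
where $C_\gamma$ depends only on $\gamma$.
\end{theorem}

\begin{remark}
On a single product set of probability $e^{-\ell}$, the conditional means of $\xi$ and $\chi$ can be parallel and have length of order $\sqrt\ell$. Their inner product is then of order $\ell$. Theorem \ref{th-corr} gains a factor $\sqrt\ell$ by averaging over the leaves of a protocol. For $r=1$, this factor is the difference between $\ell^{3/2}/\sqrt n$ and $\ell/\sqrt n$ in \eqref{eq-adv}, and so between the exponents $1/3$ and $1/2$.
\end{remark}

\section{Examples satisfying the main assumption}\label{sec-ex}

Let $m\ge2$, and let $V$ be the space of traceless symmetric $m\times m$ matrices. We compare projections and orthogonal matrices with Gaussian matrices through the polar decomposition. This is a classical device; see, for example, \cite{Tro12}.

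\subsection{Random projections and orthogonal matrices}

\begin{lemma}\label{lem-proj}
If $H$ is uniform in $\mathbb G_{m,j}$, then $mP_H-jI\in V$ is centered, and
\[
 \|\ip B{mP_H-jI}\|_p\le C\sqrt{p\,(p\vee j)}\,|B|,\qquad B\in V,\quad p\ge2.
\]
\end{lemma}

\begin{proof}
Let $G$ be an $m\times j$ standard Gaussian matrix. Write $G=AS$ with $S=(G^TG)^{1/2}$. Then $A$ is a uniform orthonormal frame independent of $S$, and $AA^T$ has the law of $P_H$. Since $\E S^2=mI$, we have $\E[GG^T-jI\mid A]=mAA^T-jI$. The lemma follows from Jensen's inequality and (B2), applied with $Q=I_j\otimes B$.
\end{proof}

Fix an orthonormal basis $(B_\alpha)$ of $V$. For an $m\times m$ matrix $U$, let $\pi(U)\in V\otimes V$ have coordinates $\pi(U)(\alpha,\alpha'):=\ip{UB_\alpha U^T}{B_{\alpha'}}$.

\begin{lemma}\label{lem-orth}
If $U$ is Haar distributed in $O(m)$, then $\pi(U)$ is centered, and
\[
 \|\ip v{m\pi(U)}\|_p\le Cp\,|v|,\qquad v\in V\otimes V,\quad p\ge2.
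\]
\end{lemma}

\begin{proof}
Write an $m\times m$ standard Gaussian matrix as $G=US$, with $U$ Haar distributed and independent of $S=(G^TG)^{1/2}$. The map $B\mapsto\E[SBS]$ on symmetric matrices is self-adjoint, commutes with orthogonal conjugations, and sends $I$ to $mI$. Since $V$ is irreducible under conjugation, the map acts on $V$ as a scalar $c_m$. Taking its trace gives
\[
 c_m\dim V=\tfrac12\E\big[(\Tr S)^2+\Tr S^2\big]-m\ge\tfrac12(\E\Tr S)^2 .
\]
We have $\E\Tr S^2=m^2$ and $\E\Tr S^4=2m^3+m^2$. By H\"older's inequality,
\[
 (\E\Tr S)^2\ge\frac{(\E\Tr S^2)^3}{\E\Tr S^4}\ge\frac{m^3}3.
\]
Thus $\E[\pi(G)\mid U]=c_m\pi(U)$ with $c_m\ge m/6$.

Regard $v$ as a tensor with four indices. Then $\ip v{\pi(G)}=\sum v_{ab,cd}G_{ca}G_{db}$ is a quadratic form in $G$ whose coefficient matrix has Hilbert--Schmidt norm $|v|$. Its mean is $\sum v_{aa,cc}=0$. Jensen's inequality and (B2) complete the proof.
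\end{proof}

\subsection{Tensor products}

\begin{lemma}\label{lem-tensor}
Fix $p\ge2$. Let $F$ and $F'$ be independent random vectors such that $\|\ip vF\|_p\le A|v|$ and $\|\ip{v'}{F'}\|_p\le A'|v'|$ for all $v,v'$. Then $\|\ip v{F\otimes F'}\|_p\le AA'|v|$ for all $v$.
\end{lemma}

\begin{proof}
Write $v=\sum_ae_a\otimes v_a$ with $(e_a)$ orthonormal. Conditioning on $F'$ and then using the triangle inequality in $L^{p/2}$, we obtain
\[
 \|\ip v{F\otimes F'}\|_p^2\le A^2\Big\|\sum_a\ip{v_a}{F'}^2\Big\|_{p/2}\le(AA')^2\sum_a|v_a|^2.\qedhere
\]
\end{proof}

Taking Theorem \ref{th-corr} as given for the moment, we apply it to uniform inputs.

\begin{proposition}\label{prop-uniform}
Let $x$ be uniform in $\cI_r(m,j)$, and let $\cT$ be the transcript of a deterministic protocol of cost $\ell\ge1$. Then
\[
 \Big\|\E\Big[\rho(x)-\frac jm\,\Big|\,\cT\Big]\Big\|_2\le C\Big(\frac\ell m\Big)^r\frac{\sqrt{\ell\vee j}}m .
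\]
\end{proposition}

\begin{proof}
Consider the independent, bounded and centered tensors
\[
 F_0:=muu^T-I,\qquad F_a:=m\pi(U_a)\quad(1\le a<r),\qquad F_r:=mP_H-jI.
\]
With $W:=U_{r-1}\cdots U_1$, we have
\begin{equation}\label{eq-contract}
\begin{split}
 &\sum_{\alpha_1,\dots,\alpha_r}F_0(\alpha_1)F_1(\alpha_1,\alpha_2)\cdots F_{r-1}(\alpha_{r-1},\alpha_r)F_r(\alpha_r)\\
 &\qquad=m^{r-1}\ip{WF_0W^T}{F_r}=m^{r+1}\Big(\rho(x)-\frac jm\Big).
\end{split}
\end{equation}
Each index occurs in exactly one even factor and one odd factor. Hence the sum equals $\ip\xi\chi$, where $\xi\in V^{\otimes r}$ is the tensor product of Alice's factors and $\chi\in V^{\otimes r}$ is that of Bob's.

Set $\ell_a:=\ell$ for $a<r$, and $\ell_r:=\ell\vee j$. Lemmas \ref{lem-proj} and \ref{lem-orth} give
\[
 \|\ip v{F_a}\|_p\le C\sqrt{p\,\ell_a}\,(1+p/\ell)^{1/2}|v|,\qquad0\le a\le r.
\]
Suppose that Alice has $\nu$ factors, so that $1\le\nu\le r$. We use Lemma \ref{lem-tensor} and the bound $p^{\nu/2}\le\sqrt p\,\ell^{(\nu-1)/2}(1+p/\ell)^{(\nu-1)/2}$. They show that $\xi$, divided by $C\ell^{(\nu-1)/2}\prod_{a\text{ even}}\sqrt{\ell_a}$, satisfies Assumption \ref{ass} with parameters $(\ell,r)$. The same holds for $\chi$, which has $r+1-\nu$ factors. Theorem \ref{th-corr} now gives
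\[
 \big\|\E[\ip\xi\chi\mid\cT]\big\|_2\le C\sqrt\ell\;\ell^{(r-1)/2}\prod_{a=0}^r\sqrt{\ell_a}=C\ell^r\sqrt{\ell\vee j}.
\]
Together with \eqref{eq-contract}, this proves the proposition.
\end{proof}

\section{Proof of the correlation bound}\label{sec-corr}

We first describe the idea. An orthogonal decomposition bounds the effect of each message by the movement of the speaker's conditional mean, measured against the \emph{listener's} conditional covariance. Following \cite{GSTW23}, we insert extra messages to keep that covariance small. Each extra message moves a conditional mean by a large amount while revealing a bounded amount of information. Assumption \ref{ass} then limits how many there can be.

\begin{proof}[Proof of Theorem \ref{th-corr}]
Assumption \ref{ass} with $p=2$ gives $\|\Cov\xi\|_{\rm op}\le2\cdot9^\gamma$. If $E$ is an event with $\P(E)=e^{-L}$, then H\"older's inequality with $p=2\ell+L$ gives
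\begin{equation}\label{eq-condmean}
 \big|\E[\xi\mid E]\big|^2\le e^{2L/p}\,p\,(1+p/\ell)^{2\gamma}\le C\ell\,(1+L/\ell)^{2\gamma+1}.
\end{equation}
The same bounds hold for $\chi$. Set
\[
 w(t):=(1+t/\ell)^{2\gamma},\qquad\kappa:=4\gamma+1.
\]
Let $K\ge2\cdot9^\gamma$ be a constant to be chosen in Step 3. The constants in Steps 1 and 2 do not depend on $K$.

\step{1}{A refined protocol.}
We define a sequence of integer-valued messages. Let $\cF_t$ be generated by the first $t$ of them, and let
\[
 M_t:=\E[\xi\mid\cF_t],\qquad N_t:=\E[\chi\mid\cF_t].
\]
Write $\Delta M_t:=M_t-M_{t-1}$, and similarly for other sequences. Call Alice \emph{clean} at step $t$ if $\|\Cov(\xi\mid\cF_{t-1})\|_{\rm op}\le Kw(t)$, and likewise for Bob with $\chi$. If the original protocol has reached a leaf, nothing more is sent. Otherwise, step $t$ is one of the following.
\begin{itemize}
\item An \emph{ordinary step}, if both players are clean. The next bit of the original protocol is sent.
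\item A \emph{cleaning step}, if some player, say Alice, is not clean. Let $v$ be a unit eigenvector of $\Cov(\xi\mid\cF_{t-1})$ with eigenvalue $\sigma^2>Kw(t)$, chosen as a function of the earlier messages. Alice sends an integer $J$ nearest to $\ip v{\xi-M_{t-1}}/\sigma$.
\end{itemize}
Let $\tau\le\infty$ be the total number of steps. At most $\ell$ of them are ordinary. Since $\xi$ and $\chi$ are bounded, each $\cF_t$ is finite; we discard its null atoms. The atoms are product sets, so $X$ and $Y$ are independent given $\cF_t$, and a message does not change the conditional law of the listener's input.

\emph{The listener is clean at every step.} Indeed, both players are clean at step $1$. Since $w$ increases, a clean listener at step $t$ is still clean at step $t+1$. So if step $t+1$ is a cleaning step, that player is again the listener. If it is ordinary, both players are clean.

At a cleaning step of Alice, $\sigma J$ is within $\sigma/2$ of $\ip v{\xi-M_{t-1}}$. Hence $\Var(\ip v\xi\mid\cF_t)\le\sigma^2/4$, and
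\begin{equation}\label{eq-gain}
 \E\big[|\Delta M_t|^2\mid\cF_{t-1}\big]\ge\tfrac34\sigma^2\ge\tfrac34Kw(t).
\end{equation}
The same holds for $\Delta N_t$ at a cleaning step of Bob.

\step{2}{The movement of the conditional means.}
Fix a finite horizon $t_*$, and set
\[
 \theta:=1+\frac{\tau\wedge t_*}\ell,\qquad
 \mathcal E:=\E\sum_{t\le t_*}w(t)\big(|\Delta M_t|^2+|\Delta N_t|^2\big).
\]
We claim that, for a constant $C_1$ depending only on $\gamma$,
\begin{equation}\label{eq-energy}
 \mathcal E\le C_1\ell\,\E\theta^\kappa.
\end{equation}

Let $e^{-L_t}$ be the probability of the atom of $\cF_t$ that contains the input. Let $(p_k)_{k\in\mathbb Z}$ be the conditional law of the message at a step $t\le\tau$. Its second moment is at most $9/4$, for either type of step. By the Cauchy--Schwarz inequality,
\[
 \E\big[e^{\Delta L_t/2}\mid\cF_{t-1}\big]=\sum_k\sqrt{p_k}
 \le\Big(\sum_k(1+k^2)p_k\Big)^{1/2}\Big(\sum_k\frac1{1+k^2}\Big)^{1/2}\le4.
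\]
Thus $e^{L_t/2}4^{-(\tau\wedge t)}$ is a supermartingale, and Markov's inequality gives
\[
 \P\big(L_{t_*}>(\tau\wedge t_*)\log16+y\big)\le e^{-y/2},\qquad y\ge0.
\]
It follows that $\|1+L_{t_*}/\ell\|_\kappa\le C\|\theta\|_\kappa$.

The exponents $\kappa/(2\gamma)$ and $b:=\kappa/(2\gamma+1)\in(1,2)$ are conjugate, and $\Delta M_t=0$ for $t>\tau$. H\"older's inequality, (B1) and \eqref{eq-condmean} therefore give
\begin{align*}
 \E\sum_{t\le t_*}w(t)|\Delta M_t|^2
 &\le\|\theta\|_\kappa^{2\gamma}\,\Big\|\sum_{t\le t_*}|\Delta M_t|^2\Big\|_b
 \le9\,\|\theta\|_\kappa^{2\gamma}\,\big\||M_{t_*}|^2\big\|_b\\
 &\le C\ell\,\|\theta\|_\kappa^{2\gamma}\,\|1+L_{t_*}/\ell\|_\kappa^{2\gamma+1}
 \le C\ell\,\E\theta^\kappa.
\end{align*}
The same argument applies to $N_t$, which proves \eqref{eq-energy}.

\step{3}{The number of steps.}
Comparison with an integral shows that $\sum_{t\le\tau\wedge t_*}w(t)^2\ge\ell(\theta^\kappa-1)/\kappa$. The ordinary steps contribute at most $\ell\theta^{\kappa-1}$ to this sum. By \eqref{eq-gain}, the expected contribution of the cleaning steps is at most $4\mathcal E/(3K)$. Hence, by \eqref{eq-energy},
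\[
 \frac{\E\theta^\kappa-1}\kappa\le\E\theta^{\kappa-1}+\frac{4C_1}{3K}\,\E\theta^\kappa.
\]
Choose $K:=(3\kappa C_1)\vee(2\cdot9^\gamma)$. Since $\theta$ is bounded and at least $1$, we obtain $\E\theta^\kappa\le2(\kappa+1)\E\theta^{\kappa-1}$, and so $\|\theta\|_\kappa\le2(\kappa+1)$. This holds for every $t_*$. Therefore $\tau<\infty$ almost surely, and
\begin{equation}\label{eq-energy2}
 \mathcal E\le C\ell\qquad\text{for every }t_*.
\end{equation}

\step{4}{An orthogonal decomposition.}
Define
\[
 Z_t:=\ip{M_t}\chi+\ip\xi{N_t}-\ip{M_t}{N_t}=\ip\xi\chi-\ip{\xi-M_t}{\chi-N_t}.
\]
Let $\mathcal V_t$ be the space of sums of a square-integrable $\sigma(X,\cF_t)$-measurable variable and a square-integrable $\sigma(Y,\cF_t)$-measurable variable. These spaces increase with $t$, and $Z_t\in\mathcal V_t$. By conditional independence, $\ip{\xi-M_t}{\chi-N_t}$ is orthogonal to $\mathcal V_t$. Hence $\Delta Z_t$ is orthogonal to $\mathcal V_{t-1}$, and in particular to $Z_{t-1}$. Since $Z_0=0$,
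\[
 \E Z_{t_*}^2=\sum_{t\le t_*}\E(\Delta Z_t)^2.
\]

If Alice speaks at step $t$, then $\Delta N_t=0$ and $\Delta Z_t=\ip{\Delta M_t}{\chi-N_{t-1}}$. The two vectors in this inner product are independent given $\cF_{t-1}$, and Bob is clean. Thus
\[
 \E\big[(\Delta Z_t)^2\mid\cF_{t-1}\big]\le Kw(t)\,\E\big[|\Delta M_t|^2\mid\cF_{t-1}\big].
\]
The symmetric bound holds when Bob speaks, so $\E Z_{t_*}^2\le K\mathcal E$. Since $\E[\ip\xi\chi\mid\cF_{t_*}]=\E[Z_{t_*}\mid\cF_{t_*}]$, the bound \eqref{eq-energy2} yields
\[
 \big\|\E[\ip\xi\chi\mid\cF_{t_*}]\big\|_2^2\le C\ell.
\]
Let $t_*\to\infty$. As $\tau$ is finite, the original transcript $\cT$ is measurable with respect to $\sigma(\bigcup_t\cF_t)$, up to null sets. Martingale convergence and Jensen's inequality complete the proof.
\end{proof}

\section{Proofs of the lower bounds}\label{sec-lower}

Throughout this section, $\varphi$ is the profile of a randomized protocol of cost $\ell\ge1$ on $\cI_r(n,n/2)$. The quantities $\Phi_{j,i}$ and $D_{j,i}$ are defined from $\varphi$ by \eqref{eq-PhiD}.

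\subsection{Changing the dimension of the projection}

The next lemma shows that the same profile is realized in all smaller dimensions.

\begin{lemma}\label{lem-embed}
Let $1\le j\le n/2$, $1\le i\le n/2-1$, $m=i+j$ and $\eta\in(0,1]$. There is a randomized protocol of cost $\ell$ on $\cI_r(m,j)$ that accepts each input $x$ with probability $\varphi(\eta\rho(x))$. There is also such a protocol on $\cI_1(m,j)$.
\end{lemma}

\begin{proof}
Fix a unit vector $e\in\R^{n-m}$ and a subspace $H'\subset\R^{n-m}$ of dimension $n/2-j$ that is orthogonal to $e$. This is possible because $i\le n/2-1$. The players replace their items by
\[
 \big(\sqrt\eta\,u,\sqrt{1-\eta}\,e\big),\qquad U_a\oplus I_{n-m},\qquad H\oplus H'.
\]
The result is an input in $\cI_r(n,n/2)$ with value $\eta\rho(x)$. They then apply \eqref{eq-action} with public independent Haar matrices, and run the given protocol. Neither transformation needs communication, and the transformed input has law $\mu_{\eta\rho(x)}$. This proves the first assertion.

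For the second, let $r\ge2$ and $(z,H)\in\cI_1(m,j)$. Take $u=e_1$ and $U_1=\dots=U_{r-2}=I$. Let $U_{r-1}$ be an orthogonal matrix with first column $z$, chosen as a Borel function of $z$. Then $\rho=|P_Hz|^2$. Items $r-1$ and $r$ belong to different players, so the holders of $z$ and $H$ can run the protocol just constructed.
\end{proof}

\begin{proposition}\label{prop-D}
For $i,j,m,\eta$ as in Lemma \ref{lem-embed},
\[
 |D_{j,i}(\eta)|\le C\Big(\frac\ell m\Big)^r\frac{\sqrt{\ell\vee j}}m .
\]
\end{proposition}

\begin{proof}
Run the first protocol of Lemma \ref{lem-embed} on a uniform $x\in\cI_r(m,j)$. Since $\rho(x)$ has law $\beta_{j,i}$,
\[
 D_{j,i}(\eta)=\E\big[\mathbf 1_{\{\text{accept}\}}\,(\rho(x)-j/m)\big].
\]
For each value of the public coins, acceptance is a function of the transcript. The bound follows from Proposition \ref{prop-uniform} on averaging over the coins.
\end{proof}

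The laws $\beta_{j,i}$ have densities, whereas the promise concerns the exact values $0$ and $1$. The following crude estimate, proved in Appendix \ref{app-cont}, connects the two.

\begin{lemma}\label{lem-cont}
If $\ell\le n/32$ and $0\le s\le1/4$, then $|\varphi(s)-\varphi(0)|\le3n^2\sqrt s+8e^{-n/32}$.
\end{lemma}

\subsection{Proof of the lower bound for the decision problem}\label{sec-pfdec}

\begin{proof}[Proof of \eqref{eq-adv} and of the lower bound in Theorem \ref{th-decision}]
We may assume that $\ell\le n^{1-1/(2r)}$ and that $n$ is large in terms of $r$, since otherwise \eqref{eq-adv} is trivial. In particular, we may assume that $\ell\le n/32$ and $\sqrt\ell\log n\le\sqrt n$. Set $\delta:=(\ell/n)^r$, and let $h$ be the odd element of $\{n/2-2,\,n/2-1\}$. Every application of Proposition \ref{prop-D} below has $m\ge n/4$.

\step{1}{From linear to constant dimension.}
Sum \eqref{eq-dim} over $j=1,3,\dots,h-2$, with $i=h$. By Proposition \ref{prop-D},
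\[
 |\Phi_{h,h}(1)-\Phi_{1,h}(1)|\le C\delta\sum_{j\le h}\frac{\sqrt j+\sqrt\ell}j\le C\delta\big(\sqrt n+\sqrt\ell\log n\big)\le C\delta\sqrt n.
\]

\step{2}{Shrinking the norm.}
Let $\eta_0:=n^{-2r-4}$. Apply \eqref{eq-scale} with $j=1$ and $i=h-2$, for which $m^2/(2i)\le m$. Proposition \ref{prop-D} gives
\[
 |\Phi_{1,h}(1)-\Phi_{1,h}(\eta_0)|\le C\delta\sqrt\ell\,\log(1/\eta_0)\le C\delta\sqrt n.
\]

\step{3}{The endpoints.}
The number $\Phi_{1,h}(\eta_0)$ is an average of values of $\varphi$ on $[0,\eta_0]$. By Lemma \ref{lem-cont},
\[
 |\Phi_{1,h}(\eta_0)-\varphi(0)|\le3n^{-r}+8e^{-n/32}\le C\delta.
\]
Combining the three estimates, we obtain
\begin{equation}\label{eq-half}
 \Big|\varphi(0)-\int\varphi\,d\beta_{h,h}\Big|\le C\delta\sqrt n.
\end{equation}
If the holder of $H$ first replaces it by $H^\perp$, the profile becomes $s\mapsto\varphi(1-s)$. Since $\beta_{h,h}$ is symmetric about $1/2$, the bound \eqref{eq-half} also holds with $\varphi(1)$ in place of $\varphi(0)$. This proves \eqref{eq-adv}.

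A protocol that solves the decision problem has $\varphi(1)-\varphi(0)\ge1/3$. Hence $R_r(n)\ge cn^{1-1/(2r)}$.
\end{proof}

\subsection{Proof of the lower bound for the estimation problem}\label{sec-pfest}

\begin{proof}[Proof of the lower bound in Theorem \ref{th-estimation}]
An estimate of accuracy $1/4$ solves the decision problem. This proves the bound when $\varepsilon\ge1/100$ or $n$ is bounded. Since $R_r(n,\varepsilon)$ is nonincreasing in $\varepsilon$, it remains to consider large $n$ and $10n^{-1/2}\le\varepsilon\le1/100$.

Take an estimation protocol of cost $\ell$. We may assume that $\ell\le n$, because $n^{1-1/(2r)}\varepsilon^{-1/r}\le n$. Let the protocol accept when its estimate exceeds $1/2-2\varepsilon$. Its profile satisfies $\varphi(s)\ge2/3$ for $s>1/2-\varepsilon$, and $\varphi(s)\le1/3$ for $s\le1/2-3\varepsilon$.

With $h$ as in Section \ref{sec-pfdec}, choose an odd integer $j_0\in[(1-18\varepsilon)h,(1-16\varepsilon)h]$. The mean of $\beta_{h,h}$ is $1/2$, and the mean of $\beta_{j_0,h}$ is at most $1/2-4\varepsilon$. Both variances are at most $2/n$. By Chebyshev's inequality, each law gives mass at most $1/50$ to the points at distance at least $\varepsilon$ from its mean. Hence
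\[
 \Phi_{h,h}(1)-\Phi_{j_0,h}(1)\ge\tfrac13-\tfrac2{50}\ge\tfrac14.
\]
On the other hand, this difference is a sum of at most $9\varepsilon h$ terms of the form \eqref{eq-dim}, each with $j\ge h/2$. By Proposition \ref{prop-D}, each term is at most $C(\ell/n)^r/\sqrt n$. Thus $\varepsilon\sqrt n\,(\ell/n)^r\ge c$, as required.
\end{proof}

\section{Proofs of the upper bounds}\label{sec-upper}

It is convenient to replace $P_H$ by an arbitrary symmetric matrix $B$ with $\|B\|_{\rm op}\le1$. Write $z:=U_{r-1}\cdots U_1u$.

\begin{proposition}\label{prop-upper}
For each integer $1\le b\le n$, there is a randomized exchange of $rb$ bits after which the holder of $B$ knows an unbiased estimate of $\ip z{Bz}$ with variance at most $Cn^{-1}(n/b)^{2r}$.
\end{proposition}

\begin{proof}
After subtracting a multiple of the identity, we may assume that $\Tr B=0$ and $\|B\|_{\rm op}\le2$.

To transmit a unit vector $v$, the players draw $2^b$ public independent uniform points of $S^{n-1}$. The sender names the point $y$ that maximizes $|\ip yv|$. Given $\alpha:=\ip yv$, we have $y=\alpha v+\sqrt{1-\alpha^2}\,y'$, with $y'$ uniform on the unit sphere of $v^\perp$. Therefore
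\[
 \E[\ip y{By}\mid\alpha]=\frac{n\alpha^2-1}{n-1}\,\ip v{Bv}.
\]
By (B3), $\Var(\ip y{By}\mid\alpha)\le C/n$. Also $\Var(\alpha^2)\le C/n$, because $\alpha^2$ is a $2$-Lipschitz function of the public points. With $\lambda:=(n\E\alpha^2-1)/(n-1)\le1$, it follows that
\begin{equation}\label{eq-hop}
 \E\ip y{By}=\lambda\ip v{Bv},\qquad\Var\ip y{By}\le C/n.
\end{equation}

We claim that $\lambda\ge cb/n$. The variable $n\alpha^2$ is the maximum of $2^b$ independent copies of $A:=n\zeta_1^2/|\zeta^{(n)}|^2$. For $b$ above an absolute constant,
\[
 \P(A\ge b/3)\ge\P(\zeta_1^2\ge b)\,\P(\zeta_2^2+\dots+\zeta_n^2\le2n)\ge2^{-b},
\]
and so $n\E\alpha^2\ge(1-e^{-1})b/3\ge1+cb$. For the remaining values of $b$, we use $n\E\alpha^2-1\ge\frac12\E|A-A'|$, where $A'$ is an independent copy of $A$. The right-hand side is positive for each $n$, and has a positive limit inferior by Fatou's lemma. This proves the claim.

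Now set $v_1:=u$. For $a=1,\dots,r$, the vector $v_a$ is transmitted with fresh coins and received as $y_a$. If $a<r$, the recipient sets $v_{a+1}:=U_ay_a$. Define $B_r:=B$ and $B_a:=U_a^TB_{a+1}U_a$. By \eqref{eq-hop}, the sequence $\lambda^{-a}\ip{y_a}{B_ay_a}$ is a martingale started from $\ip u{B_1u}=\ip z{Bz}$. Each increment has variance at most $C\lambda^{-2r}/n$. The last term is the required estimate.
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorems \ref{th-decision} and \ref{th-estimation}]
Take $B=P_H$ and $b=\lceil n(\varepsilon\sqrt n)^{-1/r}\rceil\le n$ in Proposition \ref{prop-upper}. The variance is then at most $C\varepsilon^2$. The average of a bounded number of independent runs is within $\varepsilon/2$ of $\rho$ with probability at least $2/3$. The last player truncates it to $[0,1]$ and announces it to accuracy $\varepsilon/2$, using at most $C\log n$ bits. This proves the upper bound in Theorem \ref{th-estimation}.

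The choice $b=\lceil n^{1-1/(2r)}\rceil$ gives bounded variance. The same averaging then solves the decision problem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-quantum}]
For the upper bound, identify $\mathbb C^{2^q}$ with $\R^n$, where $n=2^{q+1}$. Unitaries become orthogonal matrices, and the accepting measurement operator becomes a symmetric matrix $B$ with $\|B\|_{\rm op}\le1$. Alice samples a pure state from her mixed state. The players then apply Proposition \ref{prop-upper} with $b=\lceil n^{1-1/(2r)}\rceil$. This gives an unbiased estimate of the quantum acceptance probability with bounded variance, so a bounded number of independent runs computes the function.

For the lower bound, let $n=2^q$. Choose a finite net for each item of $\cI_r(n,n/2)$, fine enough that rounding all the items changes $\rho$ by at most $1/3$. On the nets, define a partial function equal to $1$ if $\rho\ge2/3$ and to $0$ if $\rho\le1/3$. It is computed by the quantum protocol that prepares $u$, applies $U_1,\dots,U_{r-1}$ and measures $P_H$. By rounding, any classical protocol for this function solves the decision problem, and Theorem \ref{th-decision} applies.
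\end{proof}

\appendix

\section{Continuity of the profile at the origin}\label{app-cont}

We recall two classical facts. Let $m\ge3$ and $|t|<1$, and let $(z,z')$ be a uniform pair of points of $S^{m-1}$ with $\ip z{z'}=t$. Suppose that $f,g\in L^2(S^{m-1})$ have spherical harmonic components $f_d,g_d$, where the sphere carries its uniform probability measure. The Funk--Hecke and Laplace formulas \cite{Mul66} give
\begin{equation}\label{eq-FH}
 \E f(z)g(z')=\sum_{d\ge0}\ip{f_d}{g_d}\,p_d(t),\qquad p_d(t)=\E\big(t+\mathrm i\sqrt{1-t^2}\,\omega\big)^d.
\end{equation}
Here $\omega$ is the first coordinate of a uniform point of $S^{m-2}$, and $p_d$ is a real polynomial of degree $d$. The second fact is Markov's inequality for polynomials \cite{BE95}: if $Q$ has degree at most $m$, then $\max|Q'|\le2m^2\max|Q|$, where both maxima are over $[-1/2,1/2]$.

\begin{proof}[Proof of Lemma \ref{lem-cont}]
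The bound is trivial for $n=4$, so let $m:=n/2\ge3$. Apply the second assertion of Lemma \ref{lem-embed} with $j=1$, $i=m-1$ and $\eta=1$. It gives a protocol of cost $\ell$ in which the players hold $z,z'\in S^{m-1}$ and accept with probability $\varphi(\ip z{z'}^2)$.

For each value of the coins, the accepted inputs form a disjoint union of at most $2^\ell$ product sets. Apply \eqref{eq-FH} to the indicators of the two sides of each such set, for which $\sum_d|\ip{f_d}{g_d}|\le1$. Summing, and averaging over the coins, we obtain numbers $c_d$ such that
\[
 \varphi(t^2)=\sum_{d\ge0}c_d\,p_d(t)\quad\text{for every }|t|<1,\qquad\sum_d|c_d|\le2^\ell.
\]

Let $|t|\le1/2$. The squared modulus of $t+\mathrm i\sqrt{1-t^2}\,\omega$ is at most $1$, and it is at most $1/2$ when $|\omega|\le1/2$. The standard bound on spherical caps gives $\P(|\omega|>1/2)\le2e^{-(m-1)/8}$. Hence, for $d>m$,
\[
 |p_d(t)|\le2^{-m/2}+2e^{-(m-1)/8}\le4e^{-n/16}.
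\]
Since $2^\ell\le e^{n/32}$, the polynomial $Q:=\sum_{d\le m}c_dp_d$ satisfies $|Q(t)-\varphi(t^2)|\le4e^{-n/32}$ on $[-1/2,1/2]$. In particular $|Q|\le5$ on this interval, and so $|Q'|\le10m^2\le3n^2$ there. Comparing $t=\sqrt s$ with $t=0$ proves the lemma.
\end{proof}

\end{document}
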